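\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,microtype}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\BP}{\mathsf{BP}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
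\DeclareMathOperator{\nat}{nat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\cro}{cr}

\title[Derivatives of pseudoisotopy spaces]{The orthogonal derivatives\\ of pseudoisotopy spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute integrally the first orthogonal derivative of the space of pseudoisotopies of a disc, which is a sphere, and we show that all the higher derivatives are finite spectra. Both results come from a description of these derivatives, for every compact manifold, in terms of stable pseudoisotopy theory. We deduce that the second Weiss derivative of $B\Top(V)$ is $\bS^{-1}\vee\bS^{-2}$, and that each of its derivatives after the first is a finite spectrum.
\end{abstract}
\maketitle

Let $M$ be a compact smooth $d$-manifold, and let $P(M)$ be its group of pseudoisotopies: the diffeomorphisms of $M\times[0,1]$, with the corner $\partial M\times\{1\}$ rounded, which are the identity near $M\times\{0\}$. The colimit of the sequence
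$$P(M)\lra P(M\times D^1)\lra P(M\times D^2)\lra\cdots$$
is described by the algebraic $K$-theory of spaces \cite{WJR}. Igusa \cite{Igusa} proved that the first map is about $d/3$-connected, and Randal-Williams \cite{RW} proved that in general it is no more than about $d$-connected. This raises the question of what must be added to algebraic $K$-theory once stability fails.

Orthogonal calculus \cite{Weiss} makes the question precise. The functor
$$\BP_M(V):=BP(M\times D(V))$$
of an inner product space $V$ has a Taylor tower. Its constant term is stable pseudoisotopy theory, and its $m$th layer is
$\Omega^\infty((S^{V\otimes\bR^m}\wedge\Theta^{(m)}\BP_M)_{h\OO(m)})$
for an $\OO(m)$-spectrum $\Theta^{(m)}\BP_M$, the $m$th derivative. We write $\BP$ for the case where $M$ is a point. The derivatives of $\BP$ account for the derivatives of $V\mapsto B\Top(V)$ after the first, the first being Waldhausen's $\mathbf{A}(*)$ \cite{Wald}.

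Krannich and Randal-Williams \cite{KRW} determined the second derivative of $B\Top(V)$ rationally, and with it the rational stable range for discs. The rational stable range for further manifolds was found in \cite{GKK,LFME}. We know of no integral computation in the literature. We prove the following, where $\sigma$ is the sign representation of $\OO(1)$.

\begin{MainThm}\label{thm:A}\mbox{}
\begin{enumerate}[(i)]
\item There is an equivalence of $\OO(1)$-spectra $\Theta^{(1)}\BP\simeq\bS^{-2-\sigma}$.
\item For every $m\geq1$ the spectrum underlying $\Theta^{(m)}\BP$ is finite.
\end{enumerate}
\end{MainThm}

Thus the first layer of $BP(D^d)$ is $\Omega^{\infty+2}\Sigma^\infty\bR P^\infty_{d-1}$, and the first obstructions to stability are the stable homotopy groups of spheres:
$$\colim_{d\to\infty}\,\pi_{d-3+i}(P(D^{d+1}),P(D^d))\cong\pi_i^s\quad\text{for all }i.$$

We deduce Theorem \ref{thm:A} from a result about arbitrary $M$. Call a map $\pi:J\to\Lambda$ of finite sets a \emph{clustering} if each of its fibres has at least two elements. Its \emph{excess} $|J|-|\Lambda|$ is the dimension of
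$$R_\pi:=\ker(\bR^J\to\bR^\Lambda)=\bigoplus_{\lambda\in\Lambda}R_\lambda.$$
For $b\in M^\Lambda$ put $\tau_{\pi,b}:=(\bigoplus_\lambda T_{b_\lambda}M\otimes R_\lambda)-\bR^\Lambda$. For a tuple $Z=(Z_i)_{i\in J}$ of pointed finite complexes, let $M\vee Z$ be the result of attaching each $Z_i$ to $M$ at $b_{\pi(i)}$, and let $(M\vee Z)_x$ be the homotopy fibre of $M\vee Z\to M$ at $x$. We write $\partial_J$ for the multilinear Goodwillie derivative of a functor of $Z$, and $\cH$ for the stable space of smooth $h$-cobordisms. Let $\overline{\BP}_M(V)$ be the homotopy fibre of $\BP_M(V)\to\BP_M(\bR^\infty)$.

\begin{MainThm}\label{thm:B}
Let $M$ be a compact smooth manifold. The functors $E_{\pi,b}(Z)$ and $E^h_{\pi,b}(Z)$ of stable embeddings, defined at the end of Section \ref{sec:emb}, have the following properties.
\begin{enumerate}[(i)]
\item For $m\geq1$ the $\OO(m)$-spectrum $\Theta^{(m)}\Sigma^\infty\overline{\BP}_M$ has a finite filtration with associated graded
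$$\bigoplus_{[\pi]}\Big(\Iso(R_\pi,\bR^m)_+\wedge\colim_{b\in M^\Lambda}\,S^{\tau_{\pi,b}}\wedge\partial_J\Sigma^\infty E_{\pi,b}\Big)_{h\Aut(\pi)}.$$
The sum is over isomorphism classes of clusterings of excess $m$, and $\Iso$ denotes the space of linear isometries.
\item For simply-connected $Z_i$ there is a natural fibration sequence
$$\fib(\cH(M\vee Z)\to\cH(M))\lra E_{\pi,b}(Z)\lra E^h_{\pi,b}(Z)$$
and a natural equivalence $\Omega E^h_{\pi,b}(Z)\simeq\prod_{\lambda}\Omega(M\vee Z)_{b_\lambda}$. The space $E^h_{\pi,b}(Z)$ is connected if the $Z_i$ are sufficiently connected. If $M$ and $\Lambda$ are points then $E^h_{\pi,b}(Z)\simeq\bigvee_iZ_i$.
\end{enumerate}
\end{MainThm}

For $m=1$ there is only one clustering, and Theorem \ref{thm:B} and Lemma \ref{lem:chain} below give
$$\Theta^{(1)}\BP_M\simeq\colim_{b\in M}\,S^{T_bM\otimes\sigma-1}\wedge\partial_{\{1,2\}}\Sigma^\infty E_{\pi,b}.$$
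For $m\geq2$ we do not identify the attaching maps of the filtration. Our results concern the layers of the tower, and we make no claim about its convergence.

The proof of Theorem \ref{thm:B} begins by extending $\Theta^{(m)}\Sigma^\infty\overline{\BP}_M$ to a functor on a category of cobordisms with free boundary. Multiple disjunction shows that this functor is polynomial. We show that a polynomial functor is determined, up to extensions, by certain twisted homology groups, and we compute these from Genauer's theorem \cite{Genauer} on the cobordism category. Because derivatives commute with filtered colimits, the dimension can always be taken large compared with the indices of the handles involved. As a result neither parametrised surgery nor Igusa's theorem is needed.

The idea of combining a cobordism-theoretic calculation with disjunction goes back to \cite{RW}, and was developed in \cite{Krannich,KRW}. Obtaining twisted homology from auxiliary tangential structures, with an answer indexed by partitions, follows Kupers and Randal-Williams \cite{KuRW}. Section \ref{sec:poly} is modelled on functor homology, as in \cite{DV}. The comparison of cobordisms with cospans appears in \cite{RS}, and the object which governs the case $m=1$ is a relative of the barbell of Budney and Gabai \cite{BG}.

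In Section \ref{sec:top} we translate Theorem \ref{thm:A} into a statement about $B\Top(V)$: its second derivative is $\bS^{-1}\vee\bS^{-2}$, and its $k$th derivative is a finite spectrum for every $k\geq2$.

\section{Proof of Theorem \ref{thm:A}}

Throughout, categories are $\infty$-categories, and limits, colimits and fibres are homotopy invariant. The letter $c$ denotes a constant, which may change from line to line but does not depend on $V$ or on the integer $r$.

\subsection{Derivatives}

We recall some definitions from \cite{Weiss}. Let $\cJ_m(V,V')$ be the Thom space of the bundle $\bR^m\otimes(V'-V)$ over the space of isometric embeddings $V\to V'$. For an orthogonal functor $F$ to pointed spaces or to spectra, put
$$F^{(m)}(V):=\nat(\cJ_m(V,-),F).$$
This is a finite limit of values of $F$ in dimensions at least $\dim V$. The spectrum $\Theta^{(m)}F$ has $(mn)$th term $F^{(m)}(\bR^n)$.

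It follows that $\Theta^{(m)}$ preserves finite limits and filtered colimits, and depends only on the values of $F$ in high dimensions. On functors to spectra it preserves all colimits, and $\Theta^{(m)}\Omega^\infty F\simeq\Theta^{(m)}F$. It vanishes if $F(V)$ is $(a\dim V-c)$-connected for some real number $a>m$. Finally,
\begin{equation}\label{eq:shift}
\Theta^{(m)}(F(\bR\oplus-))\simeq S^{\bR^m}\wedge\Theta^{(m)}F.
\end{equation}

Call a functor to pointed spaces \emph{reduced} if $F(\bR^\infty)\simeq*$. Let $\partial_k\Id$ be the $k$th Goodwillie derivative of the identity functor of pointed spaces. It is a finite spectrum \cite{AM}, and $\partial_1\Id=\bS$.

\begin{lem}\label{lem:chain}
Let $F$ be reduced and $m\geq1$.
\begin{enumerate}[(i)]
\item Replacing $F$ by its $k$-connected cover does not change $\Theta^{(m)}\Sigma^\infty F$.
\item $\Theta^{(m)}F$ has a natural finite filtration, compatible with \eqref{eq:shift}, with quotients
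$$\Big(\partial_k\Id\wedge\bigoplus_{\substack{m_1+\cdots+m_k=m\\ m_i\geq1}}\OO(m)_+\wedge_{\prod\OO(m_i)}\bigwedge_i\Theta^{(m_i)}\Sigma^\infty F\Big)_{h\Sigma_k},\qquad 1\leq k\leq m.$$
\end{enumerate}
\end{lem}

\begin{proof}
Write $F$ as a filtered colimit of functors $F_\alpha$, each a finite colimit of functors $\cJ_0(V,-)$. By the connectivity of Stiefel manifolds, $F_\alpha(V)\to F_\alpha(\bR^\infty)$ is $(\dim V-c)$-connected. As $F$ is reduced, it is the filtered colimit of the fibres of these maps. All constructions in the statement and below preserve filtered colimits, so we may suppose that $F(V)$ is $(\dim V-c)$-connected. Then (i) is clear.

The map from $F(V)$ to the $m$th stage of the Goodwillie tower of the identity is now $((m+1)\dim V-c)$-connected. So $\Theta^{(m)}F$ is filtered with quotients $(\partial_k\Id\wedge\Theta^{(m)}(\Sigma^\infty F)^{\wedge k})_{h\Sigma_k}$ for $k\leq m$.

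It remains to differentiate a smash product. A functor to spectra whose $(a-1)$st Taylor approximation vanishes is built by colimits and shifts from the functors $\Sigma^\infty\cJ_a(V,-)$, whose value at $V'$ is $(a\dim V'-c)$-connected. Hence $\Theta^{(m)}$ vanishes on a smash product of such functors if their indices $a$ sum to more than $m$. Filter each factor of $(\Sigma^\infty F)^{\wedge k}$ by its Taylor tower. A smash product of layers of degrees $m_i$ is homogeneous of degree $\sum m_i$, with the induced derivative. This gives the formula.
\end{proof}

Now let $F$ be a functor of tuples $Z=(Z_i)_{i\in J}$ of pointed finite complexes. Let $\cro F(Z)$ be the total fibre of the cube obtained by collapsing some of the $Z_i$ to points, and let $\partial_JF$ be the spectrum formed by the $\cro F(S^r,\ldots,S^r)$. If $F$ takes values in spectra then $\cro F$ is a summand of $F$, and
$$\partial_JF=\colim_r\,S^{-r\bR^J}\wedge\cro F(S^r,\ldots,S^r)$$
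preserves colimits in $F$. For $J'\subset J$ we define $\partial_{J'}F$ by setting the other variables equal to a point.

Suppose that $F(Z)$ is $(r-c)$-connected whenever all the $Z_i$ are $r$-connected and $r$ is large. The Goodwillie towers of the identity and of $\Sigma^\infty\Omega^\infty$ then give natural finite filtrations with
\begin{align}
\mathrm{gr}\,\partial_JF&\simeq\bigoplus\partial_k\Id\wedge\bigwedge_i\partial_{J_i}\Sigma^\infty F&&\text{for $F$ valued in spaces,}\label{eq:gr1}\\
\mathrm{gr}\,\partial_J\Sigma^\infty\Omega^\infty F&\simeq\bigoplus\bigwedge_i\partial_{J_i}F&&\text{for $F$ valued in spectra.}\label{eq:gr2}
\end{align}
Both sums are over the partitions $\{J_1,\ldots,J_k\}$ of $J$.

\subsection{The case of a disc}

Let $M$ be a point, and write $\widetilde\cH(X)=\fib(\cH(X)\to\cH(*))$. By the stable parametrised $h$-cobordism theorem \cite{WJR} and the calculation of the $A$-theory of a suspension \cite{CCGH,BCCGHM}, there is a natural equivalence
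$$\widetilde\cH(\Sigma X)\simeq\prod_{k\geq2}\Omega^\infty\Sigma^\infty(X^{\wedge k})_{hC_k}$$
for connected $X$. Hence $\widetilde\cH$ takes $r$-connected wedges of spheres to $(2r-c)$-connected spaces, and its Goodwillie derivatives are
\begin{equation}\label{eq:derH}
\partial_1\cH\simeq0,\qquad\partial_k\cH\simeq(\Sigma_k)_+\wedge_{C_k}\bS^{-\bR^k}\quad(k\geq2).
\end{equation}
Note also that $\BP$ and $\overline\BP$ have the same derivatives, and that $\overline\BP$ is reduced.

\begin{proof}[Proof of Theorem \ref{thm:A} (i)]
The only clustering of excess $1$ is $\pi:\{1,2\}\to*$. It has $\Aut(\pi)=\Sigma_2$ and $R_\pi=\sigma$. By Lemma \ref{lem:chain} (ii) and Theorem \ref{thm:B} (i),
$$\Theta^{(1)}\BP\simeq S^{-1}\wedge\partial_{\{1,2\}}\Sigma^\infty E_\pi,$$
where $\OO(1)$ acts as $\Sigma_2$. Theorem \ref{thm:B} (ii) gives a fibration sequence
$$\widetilde\cH(Z_1\vee Z_2)\lra E_\pi(Z)\lra Z_1\vee Z_2.$$
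For $Z_1=Z_2=S^r$ its fibre is $(2r-c)$-connected and its base is $(r-1)$-connected, so it is a cofibration sequence in degrees up to $3r-c$. The cross-effect of $\Sigma^\infty(Z_1\vee Z_2)$ vanishes. By the Freudenthal theorem and \eqref{eq:derH} we conclude that
$$\partial_{\{1,2\}}\Sigma^\infty E_\pi\simeq\partial_2\cH\simeq\bS^{-1-\sigma}.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} (ii)]
Let $\pi:J\to\Lambda$ be a clustering and $\emptyset\neq J'\subset J$. By Theorem \ref{thm:B} (ii) there is a fibre sequence
$$\partial_{|J'|}\cH\lra\partial_{J'}E_\pi\lra\bigoplus_\Lambda\partial_{|J'|}\Id,$$
so $\partial_{J'}E_\pi$ is finite. By \eqref{eq:gr1} and induction on $|J'|$, so is $\partial_{J'}\Sigma^\infty E_\pi$.

The group $\Aut(\pi)$ acts faithfully on $R_\pi$, since every fibre of $\pi$ has at least two elements. It therefore acts freely on $\Iso(R_\pi,\bR^m)$. Each summand in Theorem \ref{thm:B} (i) is thus the colimit of a local system of finite spectra over a compact manifold, and so is finite. A clustering of excess $m$ has $|J|\leq2m$, so there are finitely many summands, and $\Theta^{(m)}\Sigma^\infty\overline\BP$ is finite for all $m\geq 1$.

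Similarly, the $k$th quotient in Lemma \ref{lem:chain} (ii) is the colimit of a local system of finite spectra over the compact manifold of unordered orthogonal decompositions of $\bR^m$ into $k$ non-zero subspaces. Hence $\Theta^{(m)}\BP$ is finite.
\end{proof}

\section{Stable embeddings of cobordisms}\label{sec:emb}

Fix $M$. By a \emph{finite space} we mean a space over $M$ having the homotopy type of a finite complex, and $\Map$ denotes maps over $M$.

Let $\cC(V)$ be the following cobordism category. Its objects are compact manifolds $N$ of dimension $d+\dim V$, possibly with boundary, together with a bundle map $\bR\oplus TN\to\bR\oplus TM\oplus V$. The space of morphisms from $N_0$ to $N_1$ is the moduli space of compact cobordisms $W$, with $\partial W=N_0\cup\partial^fW\cup N_1$, together with a bundle map $TW\to\bR\oplus TM\oplus V$ extending the given ones. No condition is imposed on the \emph{free boundary} $\partial^fW$. Disjoint union makes $\cC(V)$ symmetric monoidal, and bent cylinders show that every object $a$ has a dual $\bar a$. The space $\BP_M(V)$ is the component of the cylinder in $\cC(V)(\emptyset,M\times D(V))$.

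Products with discs make $\cC(V)$ a functor of $V$. To avoid rounding corners, equip each manifold with a function $f\leq0$ which vanishes exactly on the free boundary and is regular there. This is a contractible choice. Then interpret $W\times D(V')$ as $\{f+|v|^2\leq0\}\subset W\times V'$, with the function $f+|v|^2$.

Put $\cC:=\colim_n\cC(\bR^n)$. Passing to homotopy types gives a functor to the category $\cC^h$ of cospans of finite spaces.

\begin{lem}\label{lem:GP}
For objects $a$ and $N$ of $\cC$, declaring $N$ to be part of the free boundary gives an equivalence
$$\cC(a,N)\simeq\cC(a,\emptyset)\times_{\cC^h(a,\emptyset)}\cC^h(a,N).$$
In other words, the fibre of $\cC(a,N)\to\cC(a,\emptyset)$ over $W$ is $\Map(N,W)$.
\end{lem}

\begin{proof}
After taking the product with $D(V)$, this fibre is the space of embeddings $N\times D(V)\to\partial^f(W\times D(V))$ together with a homotopy between the two resulting bundle maps. The handle dimension of the source does not depend on $V$. So by general position and immersion theory, the map to the corresponding space of formal immersions is $(\dim V-c)$-connected. That space consists of the maps $N\to\partial^f(W\times D(V))$ over a sphere bundle on $M$ with fibres of dimension at least $\dim V$. The projection of this bundle and the map $\partial^f(W\times D(V))\to W$ are both $(\dim V-c)$-connected. Thus the map from the fibre to $\Map(N,W)$ is $(\dim V-c)$-connected, and we take the colimit.
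\end{proof}

The same estimate holds for embeddings which are prescribed on a codimension zero submanifold of $N$.

The right-hand side in Lemma \ref{lem:GP} is a presheaf in $a$ which depends contravariantly on the finite space $N$. It is representable, because every finite space has a thickening with the required tangent bundle. So by Yoneda's lemma, finite spaces give objects of $\cC$ in a contravariantly functorial way.

Let $\cT:=\cC_{\emptyset/}$. By a \emph{manifold} we now mean a point $W\in\cC(\emptyset,\emptyset)$. By Lemma \ref{lem:GP}, a manifold $W$ and a map of finite spaces $N\to W$ determine an object $(W,N)$ of $\cT$. It depends contravariantly on $N$, and every object is of this form. Geometrically, a morphism $(K,L)\to(W,N)$ is a decomposition $W=K\cup_LU$ with $N\subset U$. We call $U$ its \emph{complement}.

In $\cT^h:=\cC^h_{\emptyset/}$, a morphism $(K,L)\to(W,N)$ is a pushout decomposition $W\simeq K\cup_LU$ together with a lift of $N\to W$ to $U$. Mapping spaces in an undercategory are fibres of composition maps. So Lemma \ref{lem:GP} and duality give the following.

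\begin{enumerate}[(a)]
\item The fibre of $\cT(A,(W,N))\to\cT(A,(W,\emptyset))$ over a morphism with complement $U$ is the space $\Map_W(N,U)$ of lifts, naturally in $N$.
\item $\cT((K,K),(W,N))\simeq\Map(K,W)$. Indeed, $(K,K)$ is a cylinder, and composing with it frees a part of the boundary.
\end{enumerate}

The fibre of $\cC(\emptyset,N)\to\cC^h(\emptyset,N)$ through $(W,N)$ is a functor on $\cT$. By Lemma \ref{lem:GP} it inverts the morphisms $(W,W)\to(W,N)$, so by (b) it is a functor of the finite space $W$. Taking $N=W$ shows that it is the stable $h$-cobordism space $\cH(W)$, with its usual functoriality. Hence:

\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item The fibre of $\cT(A,(W,N))\to\cT^h(A,(W,N))$ through a morphism with complement $U$ is $\fib(\cH(U)\to\cH(W))$.
\end{enumerate}

Let $K$ be a manifold, $x:J\to K$ a finite family of points, and $Z=(Z_i)_{i\in J}$. Attach $Z_i$ to $K$ at $x_i$ and put
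$$A_Z:=(K,K\vee Z).$$
This is contravariant in $Z$ and has $(K,K)$ as a retract. For $T=(W,N)$ and $\phi:K\to W$, let $E_\phi(Z;T)$ be the fibre of $\cT(A_Z,T)\to\Map(K,W)$ over $\phi$. The retraction gives it a basepoint, whose complement is $W\vee Z$. Define $E^h_\phi(Z;T)$ in the same way using $\cT^h$.

\begin{prop}\label{prop:E}
For simply-connected $Z_i$ there is a natural fibration sequence
$$\fib(\cH(W\vee Z)\to\cH(W))\lra E_\phi(Z;T)\lra E^h_\phi(Z;T)$$
and a natural equivalence
$$\Omega E^h_\phi(Z;T)\simeq\fib\big(\Map_W(W,W\vee Z)\to\Map_W(K\sqcup N,W\vee Z)\big).$$
If the $Z_i$ are $r$-connected then $E^h_\phi(Z;T)$ and $E_\phi(Z;T)$ are $(r-c)$-connected, with $c$ independent of $\phi$.
\end{prop}

\begin{proof}
The fibration sequence is (c). A point of $E^h_\phi$ is a space $U$ over $W$, with lifts of $K\vee Z$ and $N$, such that $K\cup_{K\vee Z}U\to W$ is an equivalence. Let $\widetilde E$ be the space of such points together with a section $W\to U$ extending the lift of $K\sqcup N$.

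A point of $\widetilde E$ is the same as a factorisation $W\vee Z\to U\to W$ for which $W\cup_{W\vee Z}U\to W$ is an equivalence. The map $W\vee Z\to W$ is $2$-connected. By van Kampen's theorem and homology with local coefficients, the condition therefore says that $W\vee Z\to U$ is an equivalence. So $\widetilde E$ is contractible, and $\Omega E^h_\phi$ is the fibre of $\widetilde E\to E^h_\phi$, which is as stated.

If the $Z_i$ are $r$-connected then so is the map $U\to W$, for every point of $E^h_\phi$. For $r$ larger than the dimension of $(W,K\sqcup N)$ the required section exists, so $E^h_\phi$ is connected. The formula for its loop space gives its connectivity. That of $E_\phi$ follows, since $\cH$ takes $r$-connected maps to $(r-c)$-connected maps.
\end{proof}

Given a clustering $\pi:J\to\Lambda$ and $b\in M^\Lambda$, let $K_b$ be the disjoint union of the discs $D(\bR\oplus T_{b_\lambda}M)$, and let $x_i$ be the centre of the disc indexed by $\pi(i)$. Let $T_M=(M\times[0,1],M)$ be the cylinder. As $\Map(K_b,M)$ is contractible, we may define
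$$E_{\pi,b}(Z):=E_\phi(Z;T_M)=\cT(A_Z,T_M),\qquad E^h_{\pi,b}(Z):=E^h_\phi(Z;T_M).$$

\section{Polynomial functors of cobordisms}\label{sec:poly}

Say that a functor $L$ from $\cT$ to spectra has \emph{degree $\leq j$} if, for every manifold $W$, the functor $N\mapsto L(W,N)$ takes strongly cocartesian $(j+1)$-cubes of finite spaces over $W$ to cartesian cubes. Such functors are closed under colimits and shifts. Only the zero functor has degree $\leq-1$. Our basic examples will be
$$G_{K,x}:=\partial_J\big(Z\mapsto\Sigma^\infty_+\cT(A_Z,-)\big).$$

Let $\cS_j$ be the category of finite spaces $Y$ with a map $y:J\to Y$ from a set with $j$ elements. Its morphisms are maps of spaces together with compatible bijections of the sets. Write $h_{K,x}:=\Sigma^\infty_+\cS_j((K,x),-)$.

Given $\psi:W\to Y$, let $W_{y_i}$ and $N_{y_i}$ be the fibres over $y_i$, and put
$$Q_{y_i}(W,N):=\fib(\Sigma^\infty_+N_{y_i}\to\Sigma^\infty_+W_{y_i}).$$
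A morphism $(W',N')\to(W,N)$ with complement $U$ induces a collapse map
$$Q_{y_i}(W,N)\lra Q_{y_i}(W,U)\simeq Q_{y_i}(W',N').$$
So we may define a presheaf on $\cT$ and a coend by
$$w_{Y,y}(W,N):=\colim_{\psi\in\Map(W,Y)}\,\bigwedge_{i\in J}Q_{y_i}(W,N),\qquad\Phi_jL(Y,y):=w_{Y,y}\otimes_\cT L.$$
Then $\Phi_jL$ is a functor from $\cS_j$ to spectra, and $\Phi_j$ preserves colimits.

\begin{lem}\label{lem:G}
Let $x$ consist of $j$ points. Then $G_{K,x}$ has degree $\leq j$. Moreover $\Phi_jG_{K,x}\simeq h_{K,x}$, and $\Phi_kG_{K,x}\simeq0$ for $k\neq j$.
\end{lem}

\begin{proof}
Take $Z_i=S^r$ and a strongly cocartesian $(j+1)$-cube $N_\bullet$ over $W$. By (a) the cube $E_\phi(Z;(W,N_\bullet))$ is strongly cartesian, and by Proposition \ref{prop:E} its vertices are $(r-c)$-connected. By the dual Blakers--Massey theorem \cite[Theorem 2.4]{CalcII} it is $((j+1)r-c)$-cocartesian. Take suspension spectra, the colimit over $\phi$, and the summand $\cro$, and desuspend $jr$ times. The total cofibre of the result is $(r-c)$-connected, so it vanishes in the colimit over $r$.

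Let $\Omega_{y,y'}$ denote the space of paths from $y$ to $y'$. For $y:J'\to Y$, Yoneda's lemma gives
\begin{equation}\label{eq:wA}
w_{Y,y}\otimes_\cT\Sigma^\infty_+\cT(A_Z,-)\simeq w_{Y,y}(A_Z)\simeq\colim_{\psi:K\to Y}\,\bigwedge_{i\in J'}\bigoplus_{l\in J}\Sigma^\infty_+\Omega_{\psi(x_l),y_i}\wedge Z_l.
\end{equation}
This expands as a sum over functions $J'\to J$. The functor $\partial_J$ annihilates the terms which are not indexed by bijections, and the others give $h_{K,x}(Y,y)$.
\end{proof}

\begin{prop}\label{prop:top}
Let $L$ have degree $\leq j$.
\begin{enumerate}[(i)]
\item For a manifold $Y$ with $j$ points $y$, applying $\Phi_j$ gives an equivalence
$$\map(G_{Y,y},L)\lra\map(h_{Y,y},\Phi_jL)=\Phi_jL(Y,y).$$
\item If $\Phi_jL\simeq0$ then $L$ has degree $\leq j-1$.
\end{enumerate}
\end{prop}

\begin{proof}
We use two facts about a $j$-excisive functor with stable target. Its $j$th cross-effect is linear in each variable, and this cross-effect vanishes if and only if the functor is $(j-1)$-excisive; see \cite[\S3]{CalcIII} and \cite[\S\S6.1.3--6.1.4]{HA}. We apply them to $N\mapsto L(Y,N)$, as a functor to the opposite of the category of spectra.

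For any functor $L'$ on $\cT$, let $\gamma L'(Y,y)$ be the value at $Z=(S^0,\ldots,S^0)$ of the cross-effect of $Z\mapsto L'(Y,Y\vee Z)$. It is a summand of $L'(Y,Y\sqcup J)$. By Yoneda's lemma and multilinearity,
\begin{equation}\label{eq:corep}
\map(G_{Y,y},L)\simeq\lim_r\,S^{r\bR^J}\wedge\cro L(Y,Y\vee S^r\vee\cdots\vee S^r)\simeq\gamma L(Y,y).
\end{equation}
A linear functor of finite retractive spaces over $Y$ vanishes if it vanishes on every $Y\sqcup\{\mathrm{pt}\}$, by induction over cells. So $L$ has degree $\leq j-1$ if and only if \eqref{eq:corep} vanishes for all $(Y,y)$. In particular (i) implies (ii).

By descending induction, a functor of degree $\leq j$ is zero if it receives only trivial maps from all shifts of the $G_{K,x}$ with at most $j$ points. These functors have degree $\leq j$ themselves, so they generate the functors of degree $\leq j$ under colimits and shifts. By \eqref{eq:corep}, both sides of (i) preserve colimits of such functors. Both sides vanish on $G_{K,x}$ if $x$ has fewer than $j$ points. It remains to treat $L=G_{K,x}$ when $x$ has exactly $j$ points.

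The fibre of $Y\sqcup J$ over $y_i$ contains two evident points, namely $i\in J$ and $y_i\in Y$. Their difference is a class $\iota_i\in\pi_0Q_{y_i}(Y,Y\sqcup J)$. Let $\iota\in\pi_0w_{Y,y}(Y,Y\sqcup J)$ be the product of the $\iota_i$, taken at $\psi=\mathrm{id}$. Under \eqref{eq:corep}, the map in (i) is the map
$$\gamma L(Y,y)\lra\Phi_jL(Y,y)$$
given by pairing with $\iota$. This map is defined for every functor on $\cT$, and commutes with colimits. So it is enough to show that it is $((j+1)r-c)$-connected for the functor $L'=\Sigma^\infty_+\cT(A_Z,-)$, where $A_Z=(K,K\vee Z)$ and $Z_l=S^r$.

By (a), the fibre of $\cT(A_Z,(Y,Y\sqcup J))\to\cT(A_Z,(Y,Y))$ over a morphism with complement $U$ is $\prod_iU_{y_i}$. The factors are $(r-1)$-connected, and are pointed by the lift of $Y$. Hence
$$\gamma L'(Y,y)\simeq\colim_{\cT(A_Z,(Y,Y))}\,\bigwedge_i\Sigma^\infty U_{y_i}.$$
By Proposition \ref{prop:E}, the section $\Map(K,Y)\to\cT(A_Z,(Y,Y))$ is $(r-c)$-connected. Restricting the colimit along it gives a $((j+1)r-c)$-connected map
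$$\colim_{\phi:K\to Y}\,\bigwedge_i\Sigma^\infty(Y\vee Z)_{y_i}\lra\gamma L'(Y,y).$$
By \eqref{eq:wA} its source is $w_{Y,y}(A_Z)=\Phi_jL'(Y,y)$. The collapse map of a morphism sends $\iota_i$ to the difference between the chosen point of $U_{y_i}$ and the basepoint. So this map, followed by pairing with $\iota$, is the identity. The claim follows.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

Part (ii) is Proposition \ref{prop:E} for $K=K_b$ and $T=T_M$, apart from its last sentence. For that, let $M$ and $\Lambda$ be points. A point of $E^h_{\pi,b}(Z)$ is then an equivalence $\bigvee Z_i\to U$ together with a further point of $U$, so $E^h_{\pi,b}(Z)\simeq\bigvee Z_i$. The rest of this section proves part (i).

\subsection{The derivatives as polynomial functors}

Let $\cT_n:=\cC(\bR^n)_{\emptyset/}$, so that $\cT=\colim_n\cT_n$. For an object $T:\emptyset\to N$ of $\cT_n$, let $X_T(V)$ be the basepoint component of the fibre of
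$$\cC(\bR^n\oplus V)(\emptyset,N\times D(V))\lra\cC(\emptyset,N)$$
through $T\times D(V)$. This is a reduced orthogonal functor, natural in $T$. By \eqref{eq:shift}, the spectra
$$L_m(T):=S^{-n\bR^m}\wedge\Theta^{(m)}\Sigma^\infty X_T$$
assemble to a functor $L_m$ from $\cT$ to $\OO(m)$-spectra. By Lemma \ref{lem:chain} (i),
$$L_m(T_M)\simeq\Theta^{(m)}\Sigma^\infty\overline\BP_M.$$

\begin{lem}\label{lem:degree}
The functor $L_m$ has degree $\leq2m$.
\end{lem}

\begin{proof}
After stabilising $W$, any strongly cocartesian $(2m+1)$-cube over $W$ is represented by codimension zero submanifolds
$$N_S=N\cup\bigcup_{i\in S}H_i\subset\partial W,$$
where the $H_i$ are disjoint unions of handles attached to $N$. Consider the cube $S\mapsto X_{(W,N_S)}(V)$ for $\dim V$ large.

Let $\mathrm{Emb}_S(V)$ be the space of embeddings $N_S\times D(V)\to\partial(W\times D(V))$ relative to $N\times D(V)$, together with a homotopy of bundle maps. As in Lemma \ref{lem:GP}, the fibre of $X_{(W,N_S)}(V)\to X_{(W,N)}(V)$ is the fibre of
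$$\mathrm{Emb}_S(V)\lra\Map(N_S,W\ \mathrm{rel}\ N),$$
and is $(\dim V-c)$-connected.

The theorem of Goodwillie and Klein \cite{GK} (see also \cite[\S2]{GKK}) concerns $k\geq2$ disjoint pieces of handle dimensions $q_i\leq e-3$ in a manifold of dimension $e$. It says that the associated $k$-cube of embedding spaces is $(3-e+\sum(e-q_i-2))$-cartesian. In our case the $q_i$ do not depend on $V$, while $e=\dim V+c$. The cubes of maps and of bundle maps are strongly cartesian. So each face of our cube of dimension $k\geq2$ is $((k-1)\dim V-c)$-cartesian.

It follows that each face of dimension $k\geq1$ is $(\frac k2\dim V-c)$-cartesian. By \cite[Theorem 2.6]{CalcII}, the cube is $(\frac{2m+1}2\dim V-c)$-cocartesian. Thus $\Theta^{(m)}\Sigma^\infty$ of its total cofibre vanishes.
\end{proof}

\subsection{Twisted homology}

Let $Y$ be a finite space and $\cZ$ a parametrised spectrum over $Y$. Write $\xi$ for the pullback of $TM$ to $Y$. Let $Y_V\to Y$ be the fibration with fibres $\Omega^\infty(S^{\xi_y\oplus V}\wedge\cZ_y)$, which contains $Y$ as its zero section.

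A \emph{decoration} of a cobordism $W$ in $\cC(V)$ is a lift of $W\to M$ to a map of pairs $(W,\partial^fW)\to(Y_V,Y)$, and similarly for objects. Let $\cC'(V)$ be the cobordism category of decorated manifolds. Again all its objects have duals. The assembly maps $S^{V'}\wedge\Omega^\infty(-)\to\Omega^\infty(S^{V'}\wedge-)$ make it a functor of $V$, with colimit $\cC'$.

By Poincar\'e duality, the space of decorations of $T=(W,N)$ is
\begin{equation}\label{eq:F}
\cF(T)=\colim_{\psi:W\to Y}\,\Omega^\infty\fib\big(\colim_N\psi^*\cZ\to\colim_W\psi^*\cZ\big).
\end{equation}
Restriction of decorations corresponds to the collapse maps of Section \ref{sec:poly}. In particular, products with discs do not change the space of decorations, and the same holds for objects. So decorating does not change the spaces $X_T(V)$. The category $\cT'_n:=\cC'(\bR^n)_{\emptyset/}$ is the right fibration over $\cT_n$ classified by $\cF$.

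Genauer's theorem \cite{Genauer} (see \cite{LF} for this formulation) identifies the classifying space of a cobordism category with free boundary, for a tangential structure $(\theta,\theta^\partial)$ of pairs. The Pontrjagin--Thom map is an equivalence from it to $\Omega^{\infty-1}\cofib(\Sigma^{-1}MT\theta^\partial\to MT\theta)$. For us $\theta$ is the bundle $\bR\oplus\xi\oplus V$ over $Y_V$, and $\theta^\partial$ is the vertical tangent bundle of the sphere bundle $S(\bR\oplus\xi\oplus V)\to Y$. So
$$|\cC'(V)|\simeq\Omega^\infty\cofib\big(S(\bR\oplus\xi\oplus V)^{-\xi-V}\to Y_V^{-\xi-V}\big).$$
This is natural in $V$, because the collapse map of $W\times D(V')$ is the $V'$-fold suspension of that of $W$. The cofibre is an extension of
$$\colim_{y\in Y}\,S^{-\xi_y-V}\wedge\Sigma^\infty\Omega^\infty(S^{\xi_y\oplus V}\wedge\cZ_y)$$
by the constant functor $\Sigma\Sigma^\infty_+Y$. Hence $\Psi(V):=\fib(|\cC'(V)|\to|\cC'|)$ is $\Omega^\infty\rho(V)$, where
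\begin{equation}\label{eq:rho}
\rho(V):=\colim_{y\in Y}\,\fib\big(S^{-\xi_y-V}\wedge\Sigma^\infty\Omega^\infty(S^{\xi_y\oplus V}\wedge\cZ_y)\to\cZ_y\big).
\end{equation}

\begin{prop}\label{prop:scan}
There is an equivalence of $\OO(m)$-spectra
$$\Sigma^\infty_+\cF\otimes_\cT L_m\simeq\Theta^{(m)}\Sigma^\infty\Omega\Psi,$$
natural in $(Y,\cZ)$.
\end{prop}

\begin{proof}
Write $\cC'_n:=\cC'(\bR^n)$. The projection $\cC'_n\times_{\cC'}\cC'(\bR^n\oplus V)\to\cC'_n$ has a section, given by the product with $D(V)$. Keep only the objects, and the components of morphism spaces, which this section hits. This gives a category $\cD_n(V)$ and functors
$$\cC'_n\overset{s}\lra\cD_n(V)\overset{p}\lra\cC'_n$$
with $ps=\mathrm{id}$. Let $\Psi_n(V)$ be the fibre of $|p|$ over $\emptyset$. It is a reduced functor.

\emph{Step 1: $\colim_{T\in\cT'_n}X_T(V)\simeq\Omega\Psi_n(V)$.}
For $a\in\cC'_n$, let $\beta_a:(\cC'_n)_{a/}\to\cT'_n$ send $f:a\to b$ to the dual morphism $\emptyset\to\bar a\sqcup b$. This functor has the left adjoint $T\mapsto\mathrm{id}_a\sqcup T$, so it is cofinal. The fibre of $\cD_n(V)(sa,sb)\to\cC'_n(a,b)$ over $f$ is $X_{\beta_a(f)}(V)$. So the comma category $sa/s$ has classifying space
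$$|sa/s|\simeq\colim_{b\in\cC'_n}\cD_n(V)(sa,sb)\simeq\colim_{f\in(\cC'_n)_{a/}}X_{\beta_a(f)}(V)\simeq\colim_{T\in\cT'_n}X_T(V).$$

Let $u:a\to a'$ be a morphism of $\cC'_n$. Gluing on $u$ is a natural transformation $\beta_{a'}\Rightarrow\beta_a\circ u^*$, and this induces the map $|sa'/s|\to|sa/s|$. That map therefore commutes with the identifications above, so it is an equivalence. Every morphism of $\cD_n(V)$ is homotopic to one of the form $s(u)$. Hence Quillen's Theorem B applies, and identifies $|s\emptyset/s|$ with the fibre of $|s|$. This fibre is $\Omega\Psi_n(V)$, since $ps=\mathrm{id}$.

The equivalence is natural in $V$ and compatible with increasing $n$. As $\Theta^{(m)}\Sigma^\infty_+$ preserves colimits, we obtain
\begin{equation}\label{eq:step1}
\Sigma^\infty_+\cF\otimes_\cT L_m\simeq\colim_n\,S^{-n\bR^m}\wedge\Theta^{(m)}\Sigma^\infty\Omega\Psi_n.
\end{equation}

\emph{Step 2: the maps $\Psi_n(V)\to\Psi(\bR^n\oplus V)$ induce equivalences}
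\begin{equation}\label{eq:step2}
\colim_n\,S^{-n\bR^m}\wedge\Theta^{(m)}\Sigma^\infty\Psi_n\simeq\Theta^{(m)}\Sigma^\infty\Psi\quad\textit{for all }m\geq1.
\end{equation}
Write $\mathrm{N}_k$ for the space of $k$-simplices of a category. For $t\in \mathrm{N}_k\cC'$, let $F_t(V)$ be the fibre of $\mathrm{N}_k\cC'(V)\to \mathrm{N}_k\cC'$ over $t$. Let $I_k$ be the fibre of $\mathrm{N}_k\cC'\to|\cC'|$. Then
$$\Psi(V)\simeq\colim_{[k]\in\Delta^{\mathrm{op}}}\,\colim_{t\in I_k}F_t(V).$$
There is a similar formula for $\Psi_n(V)$. It involves the fibre $I^n_k$ of $\mathrm{N}_k\cC'_n\to|\cC'_n|$ and the fibres $F^n_t(V)$ of $\mathrm{N}_k\cD_n(V)\to \mathrm{N}_k\cC'_n$.

The functor from $\cD_n(V)$ to $\cC'_n\times_{\cC'}\cC'(\bR^n\oplus V)$ is an inclusion of components on morphism spaces. So the map $F^n_t(V)\to F_t(\bR^n\oplus V)$ has discrete fibres. Its source and target are reduced functors, pointed by $s(t)$, and they have the same $1$-connected cover. By Lemma \ref{lem:chain} (i) and \eqref{eq:shift},
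$$S^{-n\bR^m}\wedge\Theta^{(m)}\Sigma^\infty_+F^n_t\simeq\Theta^{(m)}\Sigma^\infty_+F_t.$$
Since $\colim_nI^n_k\simeq I_k$, this proves \eqref{eq:step2}.

\emph{Step 3: looping.}
The filtration of Lemma \ref{lem:chain} (ii) is compatible with \eqref{eq:shift} and with sequential colimits. So \eqref{eq:step2} implies the same statement with $\Sigma^\infty$ omitted. That statement passes to $\Omega\Psi_n$ and $\Omega\Psi$, because derivatives commute with looping. Now apply Lemma \ref{lem:chain} (ii) to these loop spaces. The quotient with $k=1$ is $\Theta^{(m)}\Sigma^\infty$, and the others involve only lower derivatives. By induction on $m$, \eqref{eq:step2} holds for $\Omega\Psi_n$ and $\Omega\Psi$. Together with \eqref{eq:step1}, this proves the proposition.
\end{proof}

For a clustering $\pi$ and $b\in M^\Lambda$, write $G_{\pi,b}$ and $h_{\pi,b}$ for the functors associated with the manifold $K_b$ and its marked points. If $\pi$ has excess $m$, put
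$$S_{\pi,b}:=\Sigma^\infty_+\Iso(R_\pi,\bR^m)\wedge S^{\tau_{\pi,b}}.$$

\begin{prop}\label{prop:Phi}
There is an $\OO(m)$-equivariant equivalence
$$\Phi_jL_m\simeq\bigoplus_{[\pi]}\Big(\colim_{b\in M^\Lambda}S_{\pi,b}\wedge h_{\pi,b}\Big)_{h\Aut(\pi)},$$
where $\pi:J\to\Lambda$ runs over the clusterings of excess $m$ with $|J|=j$.
\end{prop}

\begin{proof}
Given $y:J\to Y$ and $Z=(Z_i)_{i\in J}$, apply Proposition \ref{prop:scan} to the parametrised spectrum
$$\cZ_v=\bigoplus_{i\in J}\Sigma^\infty_+\Omega_{v,y_i}\wedge Z_i\qquad(v\in Y).$$
If $j=0$ then $\rho=0$ and both sides of the claim vanish. Otherwise apply $\partial_J$, which commutes with $\otimes_\cT$ and with $\Theta^{(m)}$.

By \eqref{eq:F} we have $\cF(T)=\colim_\psi\prod_i\Omega^\infty(Q_{y_i}(T)\wedge Z_i)$, so $\partial_J\Sigma^\infty_+\cF\simeq w_{Y,y}$. Thus
$$\Phi_jL_m(Y,y)\simeq\Theta^{(m)}\big(V\mapsto\partial_J\Sigma^\infty\Omega^\infty\Sigma^{-1}\rho(V)\big).$$
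By \eqref{eq:rho}, the spectrum $\partial_{J'}\rho(V)$ vanishes if $|J'|=1$. If $|J'|\geq2$ it is
$$\colim_{v\in Y}\,S^{(\xi_v\oplus V)\otimes(\bR^{J'}-\bR)}\wedge\Sigma^\infty_+\prod_{i\in J'}\Omega_{v,y_i},$$
where $\bR\subset\bR^{J'}$ is the diagonal. Substitute this into \eqref{eq:gr2}, and group the partitions of $J$ by isomorphism type. We find that $\partial_J\Sigma^\infty\Omega^\infty\Sigma^{-1}\rho(V)$ has a natural finite filtration, by the number $|\Lambda|$ of parts, with associated graded
$$\bigoplus_{[\pi]}\Big(S^{V\otimes R_\pi}\wedge\colim_{b\in M^\Lambda}S^{\tau_{\pi,b}}\wedge h_{\pi,b}(Y,y)\Big)_{h\Aut(\pi)}.$$
Here $\pi$ runs over all clusterings with $|J|=j$. The functor $V\mapsto\Sigma^\infty S^{V\otimes R_\pi}$ is homogeneous of degree $j-|\Lambda|$. If this degree is $m$, its derivative is $\Sigma^\infty_+\Iso(R_\pi,\bR^m)$. So only one step of the filtration contributes to $\Theta^{(m)}$, and it contributes the stated sum.
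\end{proof}

\subsection{The filtration}

We construct a sequence of functors to $\OO(m)$-spectra
$$L_m=L^{2m}\lra L^{2m-1}\lra\cdots\lra L^{-1}=0$$
such that $L^j$ has degree $\leq j$ and $\Phi_kL_m\to\Phi_kL^j$ is an equivalence for all $k\leq j$. Lemma \ref{lem:degree} starts the induction.

Given $L^j$, Propositions \ref{prop:Phi} and \ref{prop:top} (i) provide maps
$$S_{\pi,b}\lra\map(h_{\pi,b},\Phi_jL^j)\simeq\map(G_{\pi,b},L^j).$$
These are natural in $(\pi,b)$ and $\OO(m)$-equivariant. Their adjoints assemble to a map
\begin{equation}\label{eq:cell}
\bigoplus_{[\pi],\ |J|=j}\Big(\colim_{b\in M^\Lambda}S_{\pi,b}\wedge G_{\pi,b}\Big)_{h\Aut(\pi)}\lra L^j.
\end{equation}
Let $L^{j-1}$ be its cofibre. By Lemma \ref{lem:G}, the source of \eqref{eq:cell} has degree $\leq j$ and is annihilated by $\Phi_k$ for $k<j$. By construction, $\Phi_j$ takes \eqref{eq:cell} to an equivalence. So $L^{j-1}$ has degree $\leq j-1$ by Proposition \ref{prop:top} (ii), and $\Phi_kL^j\to\Phi_kL^{j-1}$ is an equivalence for $k<j$. This completes the induction.

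The fibres of the maps $L_m\to L^j$ filter $L_m$, and the quotients are the sources of the maps \eqref{eq:cell}. Evaluate at $T_M$, where $G_{\pi,b}(T_M)=\partial_J\Sigma^\infty E_{\pi,b}$. This proves Theorem \ref{thm:B} (i).\qed

\section{The derivatives of $B\Top(V)$}\label{sec:top}

Write $\mathsf{Bt}(V)=B\Top(V)$, $\mathsf{Bo}(V)=B\OO(V)$ and $\mathsf{t/o}(V)=\Top(V)/\OO(V)$. The first derivative $\mathbf{A}(*)$ of $\mathsf{Bt}$ has non-zero rational homotopy in infinitely many degrees. The other derivatives are much smaller.

\begin{thm}\label{thm:top}
There are equivalences of spectra
$$\Theta^{(2)}\mathsf{t/o}\simeq\bS^{-3}\qquad\text{and}\qquad\Theta^{(2)}\mathsf{Bt}\simeq\bS^{-1}\vee\bS^{-2}.$$
For every $k\geq2$ the spectra $\Theta^{(k)}\mathsf{t/o}$ and $\Theta^{(k)}\mathsf{Bt}$ are finite.
\end{thm}

The two equivalences were proved rationally in \cite{KRW}, where the rational $\OO(2)$-actions are also determined. Our argument identifies the action of $\OO(1)$ on $\Theta^{(2)}\mathsf{t/o}$, but not that of the whole of $\OO(2)$. The link with pseudoisotopies is the following form of smoothing theory.

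\begin{lem}\label{lem:smoothing}
For $m\geq1$ there is an equivalence of $\OO(m)$-spectra $\Theta^{(m)}\BP\simeq\Theta^{(m+1)}\mathsf{t/o}$.
\end{lem}

\begin{proof}
Put $F=\mathsf{t/o}$. Smashing with the orthogonal functor $V\mapsto S^V$ has a right adjoint. Its value on $F$ is
$$F^S(V)=\nat_{V'}(\cJ_0(V,V')\wedge S^{V'},F(V')).$$
There are homeomorphisms $\cJ_m(V,V')\wedge S^{V'}\cong S^V\wedge\cJ_{m+1}(V,V')$, compatible with composition. They give $(F^S)^{(m)}(V)\simeq\Omega^VF^{(m+1)}(V)$, and hence $\Theta^{(m)}F^S\simeq\Theta^{(m+1)}F$. So it suffices to compare $\BP$ with $F^S$.

Consider the universal bundle over $\BP(V)$, with fibre $W=D(V)\times[0,1]$. By the Alexander trick, it has a contractible space of topological trivialisations relative to the fixed end. These may therefore be chosen compatibly with products with discs. The free boundary of the bundle becomes a family of smooth structures on $D(V)$, standard near the boundary. Its vertical tangent bundle is classified by a map
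$$S^V\wedge\BP(V)\lra F(V).$$
Along $\partial^fW\times\{0\}$, the free boundary of $W\times D(V')$ is the product of $\partial^fW$ with $V'$. So these maps are natural in $V$, and they have an adjoint $\BP\to F^S$.

A point of $F^S(V)\simeq\Omega^VF^{(1)}(V)$ is a map $S^V\to F(V)$, together with an extension of $S^V\to F(V\oplus\bR)$ over the upper hemisphere of $S^{V\oplus\bR}$. The upper half of the free boundary of $W\times[-1,1]$ is
$$\partial^fW\times[0,1]\cup W\times\{1\}\cong W.$$
So in our case the extension classifies the vertical tangent bundle of $W$. Thus
$$BP(D(V))\lra\Omega^V\fib(F(V)\to F(V\oplus\bR))$$
is the usual map of smoothing theory. For $\dim V\geq5$ it is an equivalence onto the basepoint component \cite{BL}, so it induces an equivalence on $\Theta^{(m)}$ for $m\geq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
The statements about $\mathsf{t/o}$ follow from Lemma \ref{lem:smoothing} and Theorem \ref{thm:A}. There are fibre sequences
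$$\Theta^{(k)}\mathsf{t/o}\lra\Theta^{(k)}\mathsf{Bo}\lra\Theta^{(k)}\mathsf{Bt}.$$
By Arone \cite{Arone} the middle term is a shift of the dual of a finite complex, so $\Theta^{(k)}\mathsf{Bt}$ is finite. For $k=2$ the middle term is $\bS^{-1}$ \cite{Weiss}. The first map then lies in $\pi_{-3}(\bS^{-1})=0$, so its cofibre is $\bS^{-1}\vee\bS^{-2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arone} G.~Arone, \emph{The Weiss derivatives of $BO(-)$ and $BU(-)$}, Topology \textbf{41} (2002).

\bibitem{AM} G.~Arone and M.~Mahowald, \emph{The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres}, Invent. Math. \textbf{135} (1999).

\bibitem{BCCGHM} M.~B\"okstedt, G.~Carlsson, R.~Cohen, T.~Goodwillie, W.~C.~Hsiang and I.~Madsen, \emph{On the algebraic $K$-theory of simply connected spaces}, Duke Math. J. \textbf{84} (1996).

\bibitem{BG} R.~Budney and D.~Gabai, \emph{Knotted 3-balls in $S^4$}, arXiv:1912.09029.

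\bibitem{BL} D.~Burghelea and R.~Lashof, \emph{The homotopy type of the space of diffeomorphisms. I}, Trans. Amer. Math. Soc. \textbf{196} (1974).

\bibitem{CCGH} G.~Carlsson, R.~Cohen, T.~Goodwillie and W.~C.~Hsiang, \emph{The free loop space and the algebraic $K$-theory of spaces}, $K$-Theory \textbf{1} (1987).

\bibitem{DV} A.~Djament and C.~Vespa, \emph{Sur l'homologie des groupes orthogonaux et symplectiques \`a coefficients tordus}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{43} (2010).

\bibitem{Genauer} J.~Genauer, \emph{Cobordism categories of manifolds with corners}, Trans. Amer. Math. Soc. \textbf{364} (2012).

\bibitem{CalcII} T.~Goodwillie, \emph{Calculus II: Analytic functors}, $K$-Theory \textbf{5} (1991/92).

\bibitem{CalcIII} T.~Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. \textbf{7} (2003).

\bibitem{GK} T.~Goodwillie and J.~Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. \textbf{8} (2015).

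\bibitem{GKK} T.~Goodwillie, M.~Krannich and A.~Kupers, \emph{Stability of concordance embeddings}, arXiv:2207.13216.

\bibitem{Igusa} K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory \textbf{2} (1988).

\bibitem{Krannich} M.~Krannich, \emph{A homological approach to pseudoisotopy theory. I}, Invent. Math. \textbf{227} (2022).

\bibitem{KRW} M.~Krannich and O.~Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative of $B\Top(-)$}, Invent. Math. (2026), arXiv:2109.03500.

\bibitem{KuRW} A.~Kupers and O.~Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi \textbf{8} (2020).

\bibitem{LF} J.~Lobo Fernandes, \emph{Stable moduli spaces of odd-dimensional manifold triads}, arXiv:2510.17986.

\bibitem{LFME} J.~Lobo Fernandes and S.~Mu\~noz-Ech\'aniz, \emph{Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range}, arXiv:2602.08140.

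\bibitem{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{RW} O.~Randal-Williams, \emph{An upper bound for the pseudoisotopy stable range}, Math. Ann. \textbf{368} (2017).

\bibitem{RS} G.~Raptis and W.~Steimle, \emph{A cobordism model for Waldhausen $K$-theory}, J. Lond. Math. Soc. \textbf{99} (2019).

\bibitem{Wald} F.~Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, Current trends in algebraic topology, Part 1, CMS Conf. Proc. \textbf{2} (1982).

\bibitem{WJR} F.~Waldhausen, B.~Jahren and J.~Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Stud. \textbf{186} (2013).

\bibitem{Weiss} M.~Weiss, \emph{Orthogonal calculus}, Trans. Amer. Math. Soc. \textbf{347} (1995); erratum, \textbf{350} (1998).

\end{thebibliography}

\end{document}
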